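\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\eps{\varepsilon}
\def\fh{{\mathfrak h}}
\def\fp{{\mathfrak p}}
\def\fA{{\mathfrak A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cV{{\mathcal V}}
\def\Vp{V_{\rm per}}
\def\Ve{V_{\rm ext}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
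\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\title{Effective mass theorems for arbitrary and for generic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation of an electron in a crystal of small period $\eps$, on the time scale of effective mass theory. We determine the limits of the time-averaged position densities for every smooth periodic potential, in every dimension, with no assumption on the critical points or the crossings of the Bloch bands. The limits are governed by effective equations obtained by blowing up the Bloch Hamiltonian, which may contain a drift and a nonlocal projector. We also prove that, for a generic potential, all crossings are transversal and all critical points are non-degenerate, so that the classical effective mass equation gives the complete answer. The data are only assumed to be $\eps$-oscillating, and this condition can be removed if and only if the dimension is one.
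\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the problem}
We study, as $\eps$ goes to $0$ along a sequence, the solutions of
\begin{equation}\label{eq:schro}
i\partial_t\psi^\eps=-\frac12\Delta_x\psi^\eps+\frac1{\eps^2}\Vp\Big(\frac x\eps\Big)\psi^\eps+\Ve(t,x)\psi^\eps,\qquad \psi^\eps|_{t=0}=\psi^\eps_0\in L^2(\R^d).
\end{equation}
The crystal is described by $\Vp\in\cV:=C^\infty(\T^d,\R)$, where $\T^d=\R^d/\Z^d$. The external potential is always assumed to be \emph{admissible}: real, measurable, bounded, and uniformly continuous in $x$, uniformly in $t$. The problem is to compute the limits of
\[
I^\eps=\int_{t_1}^{t_2}\int_{\R^d}\phi(x)|\psi^\eps(t,x)|^2\,dx\,dt,\qquad t_1<t_2,\quad \phi\in C_c(\R^d).
\]

\subsubsection{Floquet--Bloch theory}
Set $D=-i\nabla$ and $\fh=L^2(\T^d)$. The operator
\[
P(\xi)=\tfrac12|\xi+D_y|^2+\Vp(y),\qquad \xi\in\R^d,
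\]
on $\fh$ has eigenvalues $\varrho_1(\xi)\le\varrho_2(\xi)\le\cdots$, with normalized eigenfunctions $\varphi_n(\cdot,\xi)$. We denote by $\Lambda_n$ the set of those $\xi$ at which $\varrho_n$ is simple and $\nabla\varrho_n(\xi)=0$.

Let $\Pi$ be the orthogonal projector on $\cE=\ker(P(\xi)-E)$. The \emph{velocity operators} at $(\xi,E)$ are
\[
X(\zeta)=\Pi\,\zeta\cdot(\xi+D_y)\,\Pi:\cE\to\cE,\qquad\zeta\in\R^d.
\]
We call $(\xi,E)$ a \emph{crossing} if $\dim\cE\ge2$. A crossing is \emph{transversal} if $\Id$ and the $X(\zeta)$ span the Hermitian operators of $\cE$. It is \emph{dispersive} if it is transversal, or if $\dim\cE=2$ and the $X(\zeta)$ have no common non-zero null vector.

\subsubsection{Effective mass theory}
For data prepared at a non-degenerate critical point of a simple band, the effective mass approximation is justified in~\cite{BLP,PR,AP,BBA}. Dorodnyi~\cite{Dor} treats data prepared at a fixed, possibly multiple, eigenvalue. Chabu, Fermanian Kammerer and Maci\`a allowed manifolds of critical points in~\cite{CFM2}, and crossings in~\cite{CFM3}. Their main result, \cite[Theorem~1.5]{CFM3}, gives the limits of $I^\eps$ under four hypotheses:
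\begin{itemize}
\item[\bf H0] $\psi^\eps_0(x)=U^\eps_0(x,x/\eps)$, with $U_0^\eps$ bounded in a semi-classical Sobolev space of order $s>d/2$;
\item[\bf H1] all multiplicities are at most two;
\item[\bf H2] the Hessians have constant rank near the critical sets, which are therefore Morse--Bott manifolds;
\item[\bf H3] the crossings are conical along submanifolds, and their limiting group velocities do not vanish.
\end{itemize}
The last three always hold when $d=1$. For $d\ge2$ they are presented in~\cite{CFM3} as generic, without proof.

We remove {\bf H1}, {\bf H2} and {\bf H3}, and replace {\bf H0} by a weaker condition which cannot be dispensed with. We also determine what happens for a generic crystal.

\subsection{General assumption on the initial data}
Our assumption is the following.
\begin{itemize}
\item[\bf O] The family $(\psi^\eps_0)$ is bounded in $L^2(\R^d)$. If $d\ge2$, it is moreover $\eps$-oscillating:
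\[
\lim_{R\to\infty}\limsup_{\eps\to0}\|{\bf 1}_{|\eps D|>R}\,\psi_0^\eps\|_{L^2}=0.
\]
\end{itemize}
It is implied by {\bf H0}. Indeed, the part of $U^\eps_0$ at frequencies $|\eps D_x|+|D_y|>R$ is small in the space of order $s'\in(d/2,s)$, on which the restriction to $y=x/\eps$ is bounded~\cite[Lemma~6.2]{CFM2}.

\subsection{The generic case}

\begin{theorem}\label{th:generic}
Let $d\ge1$. For $\Vp$ in a residual subset of $\cV$, every crossing is transversal and, for every $n$, $\Hess\varrho_n$ is invertible at every point of $\Lambda_n$.
\end{theorem}

The multiplicity $m$ of a transversal crossing satisfies $m^2-1\le d$. Thus a generic crystal has no crossing if $d\le2$, and satisfies {\bf H1} if $d\le7$.

Colin de Verdi\`ere~\cite{CdV} raised the question of the generic shape of the bands, and settled it for finitely many bands of small potentials in dimension two. Klopp and Ralston~\cite{KR} proved that the edges of the spectral gaps are generically simple. Recently Tao and Yang~\cite{TY} proved, for generic bounded potentials, that these edges are also non-degenerate. Theorem~\ref{th:generic} contains the $C^\infty$ version of both results, since all the $X(\zeta)$ vanish at the edge of a gap. We need it because the limit of $I^\eps$ depends on all critical points and crossings, including those inside the spectrum.

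\begin{theorem}\label{th:scalar}
Assume that every crossing is dispersive and that, for every $n$, $\Hess\varrho_n$ is invertible on $\Lambda_n$. This holds for generic $\Vp$ in any dimension, and for every $\Vp$ if $d=1$. If $(\psi^\eps_0)$ satisfies {\bf O}, there is a subsequence along which, for all $\Ve$, $t_1<t_2$ and $\phi$,
\[
\lim I^\eps=\sum_{n\ge1}\ \sum_{\xi\in\Lambda_n/2\pi\Z^d}\int_{t_1}^{t_2}\int_{\R^d}\phi(x)|\psi^{(n)}_\xi(t,x)|^2\,dx\,dt.
\]
Here $\psi^{(n)}_\xi$ solves
\[
i\partial_t\psi^{(n)}_\xi=\tfrac12\Hess\varrho_n(\xi)D_x\cdot D_x\,\psi^{(n)}_\xi+\Ve\psi^{(n)}_\xi,
\]
and $\psi^{(n)}_\xi(0)$ is the weak limit in $L^2(\R^d)$ of $e^{-i\xi\cdot x/\eps}\,\overline{\varphi_n}(x/\eps,\xi)\,\psi^\eps_0$.
\end{theorem}

For $d=1$, this extends \cite[Theorem~1.1]{CFM3} to all bounded families of $L^2(\R)$.

\subsection{The general case}

\subsubsection{Tangent Hamiltonians}
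By a \emph{Hamiltonian} we mean a family $h=(h(\eta))_{\eta\in\R^d}$, defined almost everywhere, where $h(\eta)$ is self-adjoint with compact resolvent on a closed subspace of $\fh$. The projector on this subspace is denoted by $\Pi_h(\eta)$. Functions of $h(\eta)$ are extended by $0$ on $\ker\Pi_h(\eta)$.

We require $(h(\cdot)-i)^{-1}$ to belong to $L^1_{\rm loc}(\R^d,\cK)$, where $\cK$ is the space of compact operators of $\fh$, and we give the set of Hamiltonians the topology induced by that space. We say that $h$ is \emph{trivial} if $\Pi_h=0$. Our basic example is
\[
h^\eps_{\xi,E}(\eta)=\eps^{-2}\big(P(\xi+\eps\eta)-E\big).
\]

\begin{definition}
A non-trivial Hamiltonian is \emph{tangent at $(\xi,E)$} if it is the limit of $h^{\eps_k}_{\xi_k,E_k}$ for some sequence $(\eps_k,\xi_k,E_k)\to(0,\xi,E)$.
\end{definition}

We show in Section~\ref{sec:tangent} that a tangent Hamiltonian acts inside the finite-dimensional space $\cE$ and has a rational resolvent. Moreover, the vectors $\zeta$ for which $h(\cdot+\zeta)-h$ is a constant scalar form a linear subspace $T=T_h$ of $\R^d$, and there is a unique $c=c_h\in T$ such that
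\begin{equation}\label{eq:Tc}
h(\eta+\zeta)=h(\eta)+c\cdot\zeta,\qquad\zeta\in T.
\end{equation}
In particular $h$ can be restricted to $N=T^\perp$.

A \emph{profile} is a quintuple $\fp=(\xi,E,h,v,u_0)$, where $h$ is tangent at $(\xi,E)$, $v\in T$, and $u_0\in L^2(N,\fh)$ is a unit vector with $\Pi_h(D_z)u_0=u_0$. Its \emph{effective equation} is
\begin{equation}\label{eq:eff}
i\partial_tu_\fp=h(D_z)u_\fp+\Pi_h(D_z)\big(\Ve(t,v+tc+z)\,u_\fp\big),\qquad u_\fp|_{t=0}=u_0,\quad z\in N.
\end{equation}
It has a unique solution in the range of $\Pi_h(D_z)$, and this solution has constant norm.

\subsubsection{The result}

\begin{theorem}\label{th:main}
Let $d\ge1$, let $\Vp\in\cV$ be arbitrary, and let $(\psi^\eps_0)$ satisfy {\bf O}. There exist a subsequence and a measure $\nu\ge0$ on the set of profiles, of mass at most $\limsup\|\psi^\eps_0\|^2$, such that for all $\Ve$, $t_1<t_2$ and $\phi$,
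\begin{equation}\label{eq:main}
\lim I^\eps=\int\nu(d\fp)\int_{t_1}^{t_2}\int_N\phi(v+tc+z)\,\|u_\fp(t,z)\|_\fh^2\,dz\,dt.
\end{equation}
\end{theorem}

The measure $\nu$ does not depend on $\Ve$. It is obtained from the data by formula~\eqref{eq:nu} below.

\begin{corollary}\label{cor:MB}
Assume that every crossing is dispersive and that each $\Lambda_n$ is a submanifold with $\ker\Hess\varrho_n(\xi)=T_\xi\Lambda_n$. If $(\psi^\eps_0)$ satisfies {\bf O}, then along a subsequence
\[
\lim I^\eps=\sum_{n\ge1}\int_{t_1}^{t_2}\int_{T^*\Lambda_n}\Tr_{L^2(N_\xi\Lambda_n)}\big(\phi(v+\cdot)M^t_n(\xi,v)\big)\,\nu_n(d\xi,dv)\,dt .
\]
Here $\nu_n\ge0$, $M_n^0\ge0$ has trace one, both depend only on the data, and
\[
i\partial_tM^t_n=\big[\tfrac12\Hess\varrho_n(\xi)D_z\cdot D_z+\Ve(t,v+\cdot),\,M^t_n\big].
\]
\end{corollary}

The hypotheses of the corollary follow from {\bf H1}--{\bf H3} (Section~\ref{sec:cor}), so it contains \cite[Theorem~1.5]{CFM3}. The crossing set need not be a manifold, and a double crossing which is conical in codimension at least two is dispersive whatever the tilt of the cone.

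In~\eqref{eq:main}, components along orthogonal Bloch waves add without interference. We therefore do not recover the cross terms stated for degenerate crossings in \cite[Theorem~1.8 and Proposition~1.9]{CFM3}. For two equal envelopes, those terms would double the mass.

\subsubsection{Optimality}
It is known from~\cite{CFM1}, for model Fourier multipliers, that a degenerate Hessian produces an additional term in the limit. The new features of~\eqref{eq:eff} do occur in crystals.

\begin{proposition}\label{prop:opt}
\begin{enumerate}
\item For every $\Vp$ and every profile $\fp$, there are data satisfying {\bf O} for which~\eqref{eq:main} holds with $\nu=\delta_\fp$.
\item For $d=2$, some $\Vp$ has a tangent Hamiltonian with $N=\{0\}$ and $c\ne0$. The corresponding density is $\delta(x-v-tc)$, whatever $\Ve$.
\item For $d=2$, some $\Vp$ has a tangent Hamiltonian for which $u_\fp$ is a vector field on $\R^2$ and $\Pi_h(D)$ is the Leray projector on divergence-free fields.
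\item For $d\ge8$, {\bf H1} fails on a non-empty open subset of $\cV$.
\item For every $d\ge2$, Theorem~\ref{th:main} is false without $\eps$-oscillation. For $d=2$, Theorems~\ref{th:scalar} and~\ref{th:main} both fail without it for a generic potential of small supremum norm.
\end{enumerate}
\end{proposition}

\subsection{Ideas of the proofs and organisation of the paper}
Multiplication by $\Ve$ or $\phi$ moves frequencies by a bounded amount. It therefore only couples Bloch waves lying in a window of size $\eps$ in quasi-momentum and $\eps^2$ in energy. The two-microlocal measures of~\cite{Nier,FK,CFM2} attach such windows to a submanifold chosen in advance. We keep all windows at once, as in the method of limit operators~\cite{RRS}, and organize them in a crossed product algebra, as in~\cite{GI}. The key point is that the limits are rational functions. This allows us to list the irreducible representations of the algebra, and they correspond to the equations~\eqref{eq:eff}.

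For Theorem~\ref{th:generic}, we show that the quadratic relations between Bloch waves which obstruct transversality have infinite codimension. This follows the strategy used by Greilhuber and Kepplinger~\cite{GK} for Laplace--Beltrami eigenfunctions. We apply it to Bloch waves and to their derivatives in $\xi$. The derivatives of $|\varphi_n|^2$ in $\xi$ also play a central role in~\cite{TY}, where they are handled by a different argument, specific to extrema.

Section~\ref{sec:scales} separates the scales, Section~\ref{sec:tangent} studies tangent Hamiltonians, and Section~\ref{sec:twomic} constructs $\nu$. The effective mass theorems are proved in Section~\ref{sec:proofs}, Theorem~\ref{th:generic} in Section~\ref{sec:generic}, and Proposition~\ref{prop:opt} in Appendix~\ref{app:ex}.

\section{Separation of scales and control of the oscillations}\label{sec:scales}

Fix a cell $\cB=\xi_0+[0,2\pi)^d$, and define an isometry $\cJ_\eps:L^2(\R^d)\to L^2(\R^d,\fh)$ by
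\[
\widehat{\cJ_\eps\psi}(\eta,y)={\bf 1}_\cB(\eps\eta)\sum_{k\in2\pi\Z^d}\widehat\psi(\eta+k/\eps)\,e^{ik\cdot y}.
\]
It intertwines $-\frac12\Delta+\eps^{-2}\Vp(x/\eps)$ with $\eps^{-2}P(\eps D_x)$. Let $U^\eps$ solve
\[
i\partial_tU^\eps=\eps^{-2}P(\eps D_x)U^\eps+\Ve U^\eps,\qquad U^\eps(0)=U^\eps_0:=\cJ_\eps\psi^\eps_0 .
\]
After an extraction, the images of the measures $|\widehat{\psi^\eps_0}|^2d\eta$ under $\eta\mapsto\eps\eta \bmod 2\pi\Z^d$ converge weakly. We choose $\cB$ so that the limit does not charge its faces. This excludes countably many values of each coordinate of $\xi_0$.

\begin{lemma}\label{lem:bloch}
Locally uniformly in $t$, $\ \int\phi|\psi^\eps(t)|^2dx-\int\phi\|U^\eps(t)\|_\fh^2dx\to0$.
\end{lemma}

\begin{proof}
Both terms depend continuously, uniformly in $\eps$, on $\psi^\eps_0\in L^2$ and on $\Ve,\phi\in L^\infty$. By a convolution in $x$, we may thus assume that $\Ve(t,\cdot)$ and $\phi$ have their spectrum in a ball $B(0,r)$. By the choice of $\cB$, we may also assume that the spectrum of $U^\eps_0$ is at distance at least $\delta/\eps$ from $\partial\cB/\eps$, for some $\delta>0$.

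If $W$ has its spectrum in $B(0,r)$, and the spectrum of $\cJ_\eps\psi$ is at distance more than $r$ from $\partial\cB/\eps$, then $\cJ_\eps(W\psi)=W\cJ_\eps\psi$. Hence $\cJ_\eps$ maps the terms of order less than $\delta/(r\eps)-1$ in the Dyson series of $\psi^\eps$ and $\phi\psi^\eps$ to those of $U^\eps$ and $\phi U^\eps$. The remainders tend to $0$.
\end{proof}

We shall use the following bound, for $\chi\in\mathcal S(\R^{1+d})$ and an operator-valued Fourier multiplier $m$ in $(t,x)$:
\begin{equation}\label{eq:schur}
\|\chi\,m(D)\|^2\le C_\chi\sup_{g\in\R^{1+d}}\int_{g+[0,1]^{1+d}}\|m\|^2 .
\end{equation}
It follows from $\|\widehat\chi*(mf)\|^2\le(|\widehat\chi|*\|m\|^2)(|\widehat\chi|*\|f\|^2)$. By density, if the multipliers are uniformly bounded and the supremum tends to $0$, then $\|\chi\,m(D)\|\to0$ for every $\chi\in C_c(\R^{1+d})$.

Let $\kappa_1,\kappa_2$ be smooth, compactly supported functions with values in $[0,1]$, equal to $1$ on $\overline\cB$ and on $[-1,1]$ respectively. Set
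\[
\kappa^R(\xi,E)=\kappa_1(\xi)\kappa_2(E/R),\qquad \kappa^R_\eps=\kappa^R\big(\eps D_x,P(\eps D_x)\big).
\]

\begin{lemma}\label{lem:tight}
Under {\bf O}, for every $\chi\in C_c(\R^{1+d})$,
\[
\lim_{R\to\infty}\limsup_{\eps\to0}\|\chi(1-\kappa^R_\eps)U^\eps\|_{L^2(\R^{1+d},\fh)}=0.
\]
\end{lemma}

\begin{proof}
If $m(\xi)$ is a norm continuous, compactly supported, operator-valued function, then $[m(\eps D_x),\Ve(t)]\to0$ in norm, uniformly in $t$. Indeed, we may assume that $m$ is smooth. Then $m(\eps D_x)$ is an absolutely convergent integral of translations by $\eps x'$, and $\Ve$ is uniformly continuous in $x$. By Duhamel's formula, locally uniformly in $t$,
\[
\|(1-\kappa_1(\eps D_x))U^\eps(t)\|\to0,\qquad\|(1-\kappa^R_\eps)U^\eps(t)\|\le\|(1-\kappa^R_\eps)U^\eps_0\|+o(1).
\]

Suppose that the data are $\eps$-oscillating. Write $U^\eps_0=U'+U''$, where $U'$ collects the Fourier modes in $y$ with $|k|\le K$. Then $\|P(\eps D_x)U'\|\le C_K$, so $\|(1-\kappa^R_\eps)U^\eps_0\|\le C_K/R+\|U''\|$. Since $\limsup_\eps\|U''\|\to0$ as $K\to\infty$, the result follows.

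Suppose now that $d=1$. Take $\theta\in C_c^\infty(\R_t)$ with $\theta\chi=\chi$. We have $\theta U^\eps=(D_t+\eps^{-2}P(\eps D_x)-i)^{-1}f^\eps$, where $f^\eps=(D_t\theta-i\theta-\theta\Ve)U^\eps$ is bounded in $L^2$. It is therefore enough to apply~\eqref{eq:schur} to
\[
m(\tau,\eta)=\big(1-\kappa_2(P(\eps\eta)/R)\big)\big(\tau+\eps^{-2}P(\eps\eta)-i\big)^{-1},\qquad\|m\|\le1 .
\]
The eigenvalues $E$ of $P(\xi)$ solve $\Delta(E)=2\cos\xi$, where Hill's discriminant $\Delta$ is entire and bounded on $\{|{\rm Im}\sqrt E|\le1\}$ (see~\cite{MW}). By Cauchy's estimate, $|\Delta'(E)|\le CE^{-1/2}$ for large $E$.

Fix $\tau$ and let $R$ be large. If $\|m(\tau,\eta)\|\ge1/K$, then $P(\eps\eta)$ has an eigenvalue $E\ge R$ with $|E+\eps^2\tau|\le K\eps^2$. This confines $\cos(\eps\eta)$ to an interval of length $CK\eps^2R^{-1/2}$. In any unit interval, such $\eta$ form a set of measure at most $CK^{1/2}R^{-1/4}$. The supremum in~\eqref{eq:schur} is thus at most $K^{-2}+CK^{1/2}R^{-1/4}$. Let $R$, then $K$, go to infinity.
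\end{proof}

\section{Tangent Hamiltonians}\label{sec:tangent}

\subsection{The reduced matrix}\label{sec:reduced}
Let $E$ be an eigenvalue of $P(\xi)$. For $(V',\xi')$ close to $(\Vp,\xi)$ in $C^0(\T^d)\times\R^d$, let $\Pi'$ be the spectral projector of the corresponding operator $P'$ on the eigenvalues issued from $E$. The isometry $J=\Pi'(\Pi\Pi'|_\cE)^{-1/2}:\cE\to\fh$ and the \emph{reduced matrix} $A=J^*P'J$ are analytic in $(V',\xi')$. At any point where $A$ is scalar,
\begin{equation}\label{eq:dA}
dA\cdot(W,\zeta)=J^*\big(W+\zeta\cdot(\xi'+D_y)\big)J .
\end{equation}
In this section the potential is fixed, and we write $A(\xi')$.

\subsection{Compactness and rationality}
The resolvents at $i$ of the operators $h(\eta)$ allowed in a Hamiltonian are exactly the $R\in\cK$ such that $R-R^*=2iR^*R=2iRR^*$. Hence the Hamiltonians form a closed subset of $L^1_{\rm loc}(\R^d,\cK)$. By the Stone--Weierstrass theorem, $h_k\to h$ implies $f(h_k)\to f(h)$ in $L^2_{\rm loc}(\R^d,\cK)$ for every continuous $f$ vanishing at infinity. We put
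\[
r_h(\tau,\eta)=(h(\eta)+\tau-i)^{-1}.
\]

\begin{lemma}\label{lem:compact}
Let $(\eps_k,\xi_k,E_k)\to(0,\xi,E)$. A subsequence of $h^{\eps_k}_{\xi_k,E_k}$ converges to a Hamiltonian $h$, and $r_h$ is a rational function with values in ${\rm End}(\cE)$. If $\cE\ne\{0\}$, then $h$ is also the limit of the polynomials
\begin{equation}\label{eq:Q}
Q_k(\eta)=\eps_k^{-2}\big(A(\xi_k)-E_k\big)+\eps_k^{-1}dA(\xi_k)\eta+\tfrac12d^2A(\xi)(\eta,\eta),
\end{equation}
and $(Q_k-i)^{-1}$ converges, with all its derivatives, near almost every $\eta$.
\end{lemma}

\begin{proof}
The eigenvalues which stay away from $E$ contribute $O(\eps_k^2)$ to the resolvent. In particular the limit is trivial if $\cE=\{0\}$. Otherwise, Taylor's formula shows that $(h^{\eps_k}_{\xi_k,E_k}-i)^{-1}-(Q_k-i)^{-1}\to0$ locally uniformly.

Let $m=\dim\cE$. By Cramer's rule, $(Q_k(\eta)+\tau-i)^{-1}=q_k/p_k$, where $p_k,q_k$ are polynomials in $(\tau,\eta)$ of degree at most $2m$, and $p_k$ is the determinant normalized to have norm one. At real points,
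\[
\|q_k\|\le|p_k|,\qquad|p_k(\tau,\eta)|\le(1+|\tau|)^m|p_k(0,\eta)| .
\]
So a subsequence of $(p_k,q_k)$ converges to some $(p,q)$ with $p(0,\cdot)\not\equiv0$. The quotients converge with all their derivatives where $p\neq0$. They are bounded, so they also converge in $L^1_{\rm loc}$.
\end{proof}

The group $\Gamma=\R\times\R^d$ acts on Hamiltonians by $(\tau,\zeta)\cdot h=h(\cdot+\zeta)+\tau$. Equivalently, $r_{g\cdot h}=r_h(\cdot+g)$.

\begin{lemma}\label{lem:orbit}
Let $h$ and $h'$ be tangent at $(\xi,E)$.
\begin{enumerate}
\item The stabilizer of $h$ is $S_h=\{(-c\cdot\zeta,\zeta):\zeta\in T\}$, for a linear subspace $T$ and a vector $c\in T$. This gives~\eqref{eq:Tc}.
\item If each of $h,h'$ lies in the closure of the orbit of the other, they lie in the same orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A rational function invariant under translation by $g$ is invariant under $\Z g$, hence under $\R g$. So $S_h$ is a linear subspace. It does not contain $(1,0)$, because $r_h\neq0$ and $r_h\to0$ as $\tau\to\infty$.

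(2) Let $\deg h$ be the least degree of a pair of polynomials $f=(p,q)$ with $r_h=q/p$, and fix such a pair. It suffices to show that if $g_k\cdot h\to h'$, then either $h'\in\Gamma\cdot h$ or $\deg h'<\deg h$.

Suppose that the norm of $f(\cdot+g_k)$ tends to infinity along a subsequence. After normalization, a further subsequence converges to some $(p',q')\ne0$. Since $\|q'\|\le|p'|$, we have $p'\ne0$ and $r_{h'}=q'/p'$. Translations do not change the part of $f$ of top degree, so $\deg h'<\deg h$.

Suppose that $f(\cdot+g_k)$ is bounded. We use the classical argument showing that unipotent orbits are closed. Let $f_j$ be the homogeneous parts of $f$, and let $S_j=\{g:\partial_gf_i=0\text{ for all }i\ge j\}$, so that $S_j=\Gamma$ for large $j$. Assume that $g_k=g_k'+O(1)$ with $g'_k\in S_{j+1}$. Then $f(\cdot+g'_k)$ is bounded, and its part of degree $j-1$ is $f_{j-1}+\partial_{g'_k}f_j$. Hence $g_k$ stays at bounded distance from $S_j$. By descending induction it stays at bounded distance from $S_1\subset S_h$. Therefore $h'\in\Gamma\cdot h$.
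\end{proof}

\subsection{Simple eigenvalues and dispersive crossings}

\begin{lemma}\label{lem:disp}
\begin{enumerate}
\item Let $E=\varrho_n(\xi)$ be simple. The limit $h$ of Lemma~\ref{lem:compact} is non-trivial if and only if $\eps_k^{-2}(\varrho_n(\xi_k)-E_k)$ and $\eps_k^{-1}\nabla\varrho_n(\xi_k)$ have finite limits $\alpha$ and $\beta$. In that case $\xi\in\Lambda_n$, and
\[
h(\eta)=\alpha+\beta\cdot\eta+\tfrac12\Hess\varrho_n(\xi)\eta\cdot\eta\quad\text{on }\ \C\varphi_n(\cdot,\xi).
\]
\item There is no tangent Hamiltonian at a dispersive crossing.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (1) is read off from~\eqref{eq:Q}. For (2), suppose that $h$ is non-trivial. Choose $\eta_0$ near which $R_k=(Q_k-i)^{-1}$ converges smoothly, with a non-zero limit at $\eta_0$. Let $e^k_1,\dots,e^k_m$ be an orthonormal eigenbasis of $Q_k(\eta_0)$, with eigenvalues $\mu^k_j$. After an extraction, $e^k_j\to e_j$ and $\mu^k_1$ is bounded. Since $A(\xi_k)-E_k\to0$, we have $\eps_k^2\mu_j^k\to0$ for all $j$.

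Fix $\zeta$. By~\eqref{eq:dA}, $X_k:=\eps_k\partial_\zeta Q_k(\eta_0)\to X(\zeta)$. At $\eta_0$, the derivatives
\[
\partial_\zeta R_k=-\eps_k^{-1}R_kX_kR_k,\qquad\partial_\zeta^2R_k=2\eps_k^{-2}R_kX_kR_kX_kR_k+O(1)
\]
are bounded. Take their diagonal entries at $e^k_1$. The first gives $\langle X_ke^k_1,e^k_1\rangle=O(\eps_k)$, and the second then gives
\[
\sum_{j\ge2}\frac{|\langle X_ke^k_1,e^k_j\rangle|^2}{\eps_k^2(\mu^k_j-i)}=O(1).
\]
The coefficients $\eps_k^{-2}(\mu^k_j-i)^{-1}$ do not depend on $\zeta$ and tend to infinity. Dividing by the largest one, we find numbers $\lambda_j$, not all zero, such that for all $\zeta$
\[
\langle X(\zeta)e_1,e_1\rangle=0,\qquad\sum_{j\ge2}\lambda_j|\langle X(\zeta)e_1,e_j\rangle|^2=0 .
\]
If $m=2$, this means that $X(\zeta)e_1=0$ for all $\zeta$. If the crossing is transversal, we can choose $\zeta$ with $X(\zeta)\in|e_1\rangle\langle e_j|+|e_j\rangle\langle e_1|+\R\Id$, and we get $\lambda_j=0$ for each $j$. Both conclusions are contradictions.
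\end{proof}

\section{Two-microlocal analysis}\label{sec:twomic}

\subsection{The algebra of observables}
Let $\overline\Omega$ be the closure of the set of quadruples $(\eps,\xi,E,h^\eps_{\xi,E})$, $0<\eps\le1$. By Lemma~\ref{lem:compact}, the map $(\xi,E):\overline\Omega\to\R^{d+1}$ is proper, so $\overline\Omega$ is locally compact and second countable. Let $\Omega$ be the open subset where $h$ is non-trivial. Its points with $\eps=0$ are the tangent Hamiltonians, with their base points. The group $\Gamma$ acts continuously on $\Omega$ by
\[
(\tau,\zeta)\cdot(\eps,\xi,E,h)=\big(\eps,\ \xi+\eps\zeta,\ E-\eps^2\tau,\ h(\cdot+\zeta)+\tau\big).
\]

Write $C_0$ for continuous functions vanishing at infinity, and put $e_g(t,x)=e^{i(\tau t+\zeta\cdot x)}$ for $g=(\tau,\zeta)$. A \emph{covariant pair} consists of a non-degenerate representation $\pi$ of $C_0(\Omega,\cK)$ and a strongly continuous unitary group $\pi(e_g)$, such that $\pi(e_{-g})\pi(F)\pi(e_g)=\pi(F(g\,\cdot))$. The group defines $\pi(\phi)$ for every bounded continuous function $\phi(t,x)$. We use two families of such pairs, which we call \emph{models}.
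\begin{itemize}
\item For $\omega\in\Omega$, $\pi_\omega$ acts on $L^2(\R\times\R^d,\fh)$. The function $\phi$ acts by multiplication, and $F$ acts as the Fourier multiplier of symbol $g\mapsto F(g\cdot\omega)$. We write $\pi_\eps$ when $\omega=(\eps,0,0,h^\eps_{0,0})$.
\item For $\omega=(0,\xi,E,h)\in\Omega$ and $v\in T$, $\pi_{\omega,v}$ acts on $L^2(\R\times N,\fh)$. The function $\phi$ acts by multiplication by $\phi(t,v+tc+z)$, and $F$ acts as the multiplier of symbol $g\mapsto F(g\cdot\omega)$, $g\in\R\times N$. We write $\pi_\fp$ when $(\omega,v)$ comes from a profile $\fp$.
\end{itemize}
Let $\fA=C_0(\Omega,\cK)\rtimes\Gamma$ be the crossed product. We use the following standard facts~\cite[Chapters 2 and 7]{Wil}.
\begin{itemize}
\item $\fA$ is a separable $C^*$-algebra, whose non-degenerate representations are given by the covariant pairs.
\item It is the closed span of the products $\phi F$, and also of the products $F\phi$, with $\phi\in C_0(\R^{1+d})$ and $F\in C_0(\Omega,\cK)$.
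\item Since $\Gamma$ is amenable, $\|a\|=\sup_\omega\|\pi_\omega(a)\|$.
\end{itemize}

\begin{lemma}\label{lem:irr}
An irreducible representation of $\fA$ in which the function $\eps$ acts as $0$ is equivalent to some $\pi_{\omega,v}$.
\end{lemma}

\begin{proof}
Since $\fA=(C_0(\Omega)\rtimes\Gamma)\otimes\cK$, we may discard the factor $\cK$. The representation is then given by a unitary group and a projection-valued measure on $\{\eps=0\}$. By irreducibility, every invariant Borel set has measure $0$ or $\Id$.

Apply this to the sets $\Gamma\cdot O_j$, where $(O_j)$ is a countable basis of open sets. The measure is carried by a set of points which all belong to the same sets $\Gamma\cdot O_j$. Any two of them lie in the closure of each other's orbit. By Lemma~\ref{lem:orbit}, the measure is carried by a single orbit $\Gamma\cdot\omega$.

The map $g\mapsto g\cdot\omega$ is a Borel isomorphism from $\R\times N$ onto this orbit. For $g=(-c\cdot\zeta,\zeta)\in S_h$, the operator $\pi(e_g)$ commutes with the representation, so it equals $e^{i\zeta\cdot v}$ for some fixed $v\in T$. What remains is an irreducible system of imprimitivity for the translations of $\R\times N$. By the Stone--von Neumann theorem, it is the standard one on $L^2(\R\times N)$. Decomposing $g$ along $S_h\oplus(\R\times N)$, we find that $e_g$ acts as $e_g(t,v+tc+z)$.
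\end{proof}

In each model and for real $\gamma\ne0$, let $G_\gamma=(D_t+h(D)-i\gamma)^{-1}$, where $D$ stands for $D_x$ or $D_z$. For $\gamma>0$,
\begin{equation}\label{eq:G}
G_\gamma f(t)=i\int_{-\infty}^te^{-\gamma(t-s)}e^{-i(t-s)h(D)}\Pi_h(D)f(s)\,ds ,
\end{equation}
and there is a similar formula for $\gamma<0$. Consequently
\begin{equation}\label{eq:Gbound}
\|G_\gamma\|\le|\gamma|^{-1},\qquad\|WG_\gamma\|\le|2\gamma|^{-1/2}\|W\|_{L^2_tL^\infty_x}.
\end{equation}
Admissible potentials act in the models as the functions $\phi$ do, and functions $\kappa(\xi,E)$ as the functions $F$ do. We say that an expression formed with these operators \emph{belongs to $\fA$} if some element of $\fA$ is mapped to it in every model. This property is preserved by norm limits which are uniform over the models.

\begin{lemma}\label{lem:alg}
Let $\chi\in C_c(\R^{1+d})$ and $\kappa\in C_c(\R^d\times\R)$. Let $b(t,x)$ be bounded and continuous, and let $V$ be admissible. Then $\chi\kappa G_\gamma$ belongs to $\fA$. For every $a\in\fA$, so do $ab$, $aG_\gamma$ and $aVG_\gamma$.
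\end{lemma}

\begin{proof}
Let $\rho_\delta$ be a compactly supported mollifier, and set
\[
F_\delta(\omega)=\kappa(\xi,E)\int\rho_\delta(\zeta)(h(\zeta)-i\gamma)^{-1}d\zeta .
\]
This function is continuous and compactly supported on $\overline\Omega$, and vanishes outside $\Omega$. Thus it belongs to $C_0(\Omega,\cK)$.

In $\pi_\omega$, the symbol of $F_\delta$ is obtained from that of $\kappa G_\gamma$ by mollifying the factor $(h(\eta)+\tau-i\gamma)^{-1}$ in $\eta$. On the unit cube, both symbols vanish unless $\omega$ lies in a fixed compact subset of $\overline\Omega$. The corresponding factors form a compact subset of $L^2_{\rm loc}$, on which mollification converges uniformly. Other cubes are handled by translating $\omega$. By~\eqref{eq:schur}, $\chi F_\delta$ converges in $\fA$, and each $\pi_\omega$ maps the limit to $\chi\kappa G_\gamma$. In $\pi_{\omega,v}$, the symbols converge boundedly almost everywhere, by~\eqref{eq:Tc} and rationality, so the same identification holds.

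The two descriptions of $\fA$ as a closed span show that $ab\in\fA$, and that $a$ is a limit of elements $a\chi\kappa$. Hence $aG_\gamma\in\fA$. For $aVG_\gamma$, we may replace $a$ by $a\chi$. The function $\chi V$ is a limit in $L^2(\R,C_0(\R^d))$ of functions $V_k\in C_c(\R^{1+d})$, and $aV_kG_\gamma\to a\chi VG_\gamma$ by~\eqref{eq:Gbound}.
\end{proof}

\subsection{The measure $\nu$}
We encode the data and the profiles by their damped free evolutions
\[
\Psi^\eps(t)=e^{-|t|}e^{-itP(\eps D_x)/\eps^2}U^\eps_0,\qquad\Psi_\fp(t)=e^{-|t|}e^{-ith(D_z)}u_0 .
\]
Their norms in space-time are $\|\psi^\eps_0\|$ and $1$.

For each $g$, the map $h\mapsto\dist(g,S_h)$ is lower semicontinuous. So $T$, $N$ and $c$ are Borel functions of $h$. Using Borel orthonormal frames of $N$, the triples $(\omega,v,\Psi)$, with $\Psi$ a unit vector of $L^2(\R\times N,\fh)$, form a standard Borel space. We view the profiles as a subset of it, through $\Psi=\Psi_\fp$.

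\begin{proposition}\label{prop:nu}
There exist a subsequence and a measure $\nu\geq0$ on the profiles with $\xi\in\overline\cB$, of mass at most $\limsup\|\psi_0^\eps\|^2$, such that
\begin{equation}\label{eq:nu}
\lim\langle\pi_\eps(a)\Psi^\eps,\Psi^\eps\rangle=\int\langle\pi_\fp(a)\Psi_\fp,\Psi_\fp\rangle\,\nu(d\fp),\qquad a\in\fA .
\end{equation}
\end{proposition}

\begin{proof}
Since $\fA$ is separable, the left-hand side converges along a subsequence to a positive functional $\ell$. By Choquet's theorem, $\ell$ is the integral of a measure on the pure states, with the stated bound on its mass. We shall use repeatedly that, if $\pi_\eps(a)\Psi^\eps\to0$, then almost every pure state vanishes on $a^*a$.

Apply this to $\eps a$, for $a$ in a countable dense set. We find that $\eps$ acts as $0$ in the representation of almost every pure state. By Lemma~\ref{lem:irr}, almost every pure state is of the form $\langle\pi_{\omega,v}(\cdot)\Psi,\Psi\rangle$. This state is a Borel function of $(\omega,v,\Psi)$. The Jankov--von Neumann selection theorem~\cite[Theorem~18.1]{Kec} therefore lifts our measure to a measure $\nu$ on the triples. Using the elements $af(\xi)$, where $f$ vanishes exactly on $\overline\cB$, we get $\xi\in\overline\cB$ almost everywhere.

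It remains to see that almost every triple is a profile. For $w\in C_c^\infty(\R_t)$, the function $u=e^{|t|}\Psi^\eps$ satisfies
\begin{equation}\label{eq:free}
wu=G_1\big((D_tw-iw)u\big).
\end{equation}
In other words, $\Psi^\eps$ is annihilated by $a\,we^{|t|}-a\,G_1(D_tw-iw)e^{|t|}$, which belongs to $\fA$ by Lemma~\ref{lem:alg}. Let $a$ and $w$ run through countable dense sets. For almost every triple, $u=e^{|t|}\Psi$ then satisfies~\eqref{eq:free} in the model $\pi_{\omega,v}$, for all $w$.

This implies $u=\Pi_h(D_z)u$. After applying a cutoff ${\bf 1}_{|h(D_z)|\le K}$, it also gives $w\,(D_t+h(D_z))u=0$ for all $w$. Hence $u(t)=e^{-ith(D_z)}u_0$, with $\Pi_h(D_z)u_0=u_0$ and $\|u_0\|=\|\Psi\|=1$.
\end{proof}

\section{Proof of the effective mass theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:main}}
We show that~\eqref{eq:main} holds for any $\nu$ as in Proposition~\ref{prop:nu}. Let $\chi\in C_c((0,t_0)\times\R^d)$ be real, and put $V={\bf 1}_{[0,t_0]}(t)\Ve$. Fix $\gamma>\|V\|_\infty$, and $w\in C_c^\infty(\R)$ equal to $e^{-\gamma t}$ on $[0,t_0]$. Set $b=e^{|t|}(D_tw-i\gamma w)$.

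For $\Psi=\Psi^\eps$ or $\Psi=\Psi_\fp$, consider in the corresponding model
\[
Y=\sum_{j\ge0}G_\gamma(-VG_\gamma)^jb\,\Psi .
\]
We have $G_\gamma b\Psi=we^{|t|}\Psi$, so $Y=we^{|t|}\Psi-G_\gamma VY$. By~\eqref{eq:G}, on $[0,t_0]$ this is Duhamel's formula for $e^{\gamma t}Y$. Thus $e^{\gamma t}Y$ equals $U^\eps$, respectively $u_\fp$, on that interval.

By Lemma~\ref{lem:alg} and~\eqref{eq:Gbound},
\[
a=e^{\gamma t}\chi\,\kappa^R\sum_{j\ge0}G_\gamma(-VG_\gamma)^jb
\]
belongs to $\fA$. In the model $\pi_\fp$, the function $\kappa^R$ acts as the constant $\kappa^R(\xi,E)$. In $\pi_\eps$ it acts as $\kappa^R(\eps D_x,-\eps^2D_t)$. The inequality
\[
|\kappa^R(\xi,-\eps^2\tau)-\kappa^R(\xi,E)|\le C\eps^2|\tau+\eps^{-2}E|
\]
shows that $(\kappa^R(\eps D_x,-\eps^2D_t)-\kappa^R_\eps)G_\gamma=O(\eps^2)$. Therefore $\pi_\eps(a)\Psi^\eps=\chi\kappa^R_\eps U^\eps+O(\eps^2)$. Formula~\eqref{eq:nu}, applied to $a^*a$, gives
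\[
\lim\|\chi\kappa^R_\eps U^\eps\|^2=\int\kappa^R(\xi,E)^2\,\|\chi(t,v+tc+z)u_\fp\|^2\,\nu(d\fp).
\]

Let $R\to\infty$ and use Lemmas~\ref{lem:bloch} and~\ref{lem:tight}. We obtain~\eqref{eq:main} with the test function $\chi^2$ in place of ${\bf 1}_{[t_1,t_2]}\phi$. Negative times are treated in the same way, with $\gamma<0$. On both sides, the mass of a time interval is bounded by a constant times its length, so the identity extends to ${\bf 1}_{[t_1,t_2]}\phi$.\qed

\subsection{Proof of Corollary~\ref{cor:MB}}\label{sec:cor}
By Lemma~\ref{lem:disp}, every profile sits at a point $(\xi,\varrho_n(\xi))$ with $\xi\in\Lambda_n$. Near $\xi$, the function $|\nabla\varrho_n|$ is bounded below by a multiple of the distance to $\Lambda_n$. So, in the notation of that lemma, $\xi_k$ is at distance $O(\eps_k)$ from $\Lambda_n$, and $\beta$ lies in the range of $\Hess\varrho_n(\xi)$. Hence $h$ is in the orbit of
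\[
h_{n,\xi}(\eta)=\tfrac12\Hess\varrho_n(\xi)\eta\cdot\eta,
\]
with $T=T_\xi\Lambda_n$ and $c=0$.

Moving $h$ along its orbit amounts to multiplying $\Psi_\fp$ and $u_\fp$ by a plane wave in $(t,z)$. This changes neither~\eqref{eq:main} nor~\eqref{eq:nu}, so we may assume that $h=h_{n,\xi}$. Let $\nu_n$ be the image under $\fp\mapsto(\xi,v)$ of the part of $\nu$ carried by the $n$-th band. Let $M^t_n(\xi,v)$ be the conditional average of $|u_\fp(t)\rangle\langle u_\fp(t)|$. Then~\eqref{eq:main} and~\eqref{eq:eff} become the two formulas of the corollary.\qed

\smallskip

Let us check that {\bf H1}--{\bf H3} imply the hypotheses of the corollary. For the critical sets, this is \cite[Remark~1.3]{CFM3}. At a crossing, {\bf H3} requires $\nabla\lambda_n\pm\nabla_\eta g_n\ne0$ for $\eta\neq0$ normal to the crossing set. Here $\lambda_n$ is the mean of the two eigenvalues, and $g_n$ is their half-difference, taken homogeneous of degree one in $\eta$ as in \cite[Section~5]{CFM3}.

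If a double crossing is not dispersive, then $X(\zeta)=(l\cdot\zeta)|e\rangle\langle e|$ for some $l\in\R^d$ and some unit vector $e$. Thus $\nabla\lambda_n=l/2$ and $g_n=|l\cdot\eta|/2$. The vector $l$ is normal to the crossing set, and it is non-zero if the crossing is conical. Then {\bf H3} fails at $\eta=l$.

\subsection{Proof of Theorem~\ref{th:scalar}}
We first check the hypotheses when $d=1$. Critical points are non-degenerate by \cite[Lemma~A.1]{CFM3}. Crossings are double and occur at $\xi\in\pi\Z$. In a basis of real solutions, $X(1)$ is off-diagonal, with entries proportional to the Wronskian, so it is invertible.

In general, the sets $\Lambda_n$ are countable, and we choose $\cB$ so that its faces avoid them. Normalize the profiles as in Section~\ref{sec:cor}. Fix $\xi_*\in\Lambda_n\cap\cB$, and put $E_*=\varrho_n(\xi_*)$ and $\varphi=\varphi_n(\cdot,\xi_*)$. We must identify the part $\nu_*$ of $\nu$ above $(\xi_*,E_*)$. Set
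\[
\omega^\eps_*=(\eps,\xi_*,E_*,h^\eps_{\xi_*,E_*}),\qquad\omega_*=\lim\omega_*^\eps=(0,\xi_*,E_*,h_{n,\xi_*}).
\]
The unitary operator $e^{i(E_*t/\eps^2-\xi_*\cdot x/\eps)}$ conjugates $\pi_\eps$ to $\pi_{\omega_*^\eps}$. It maps $\Psi^\eps$ to
\[
\Psi_*^\eps=e^{-|t|}e^{-ith^\eps_{\xi_*,E_*}(D)}\big(e^{-i\xi_*\cdot x/\eps}U^\eps_0\big).
\]
By a diagonal extraction we may assume that, for all $n$ and $\xi_*$, $\Psi^\eps_*$ has a weak limit $\Psi_*$ and the weak limit $\psi^{(n)}_{\xi_*}(0)$ exists.

Let $F\in C_c(\Omega,\cK)$ be supported where $(\xi,E)$ is close to $(\xi_*,E_*)$. We claim that the supports of the symbols $g\mapsto F(g\cdot\omega^\eps_*)$ stay bounded as $\eps\to0$. Indeed, if $(\tau_\eps,\zeta_\eps)$ lies in the support, Lemma~\ref{lem:disp}(1) shows that
\[
\eps^{-1}\nabla\varrho_n(\xi_*+\eps\zeta_\eps)\quad\text{and}\quad\eps^{-2}\big(\varrho_n(\xi_*+\eps\zeta_\eps)-E_*\big)+\tau_\eps
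\]
are bounded. By non-degeneracy, $\zeta_\eps$ and then $\tau_\eps$ are bounded.

It follows that, for $\phi\in C_0(\R^{1+d})$, the operator $\pi_{\omega_*^\eps}(\phi F)$ converges in norm to $\pi_{\omega_*}(\phi F)$, which is compact. These limits span a dense subspace of the compact operators. Indeed, the symbols obtained from scalar functions $F$ separate the points of $\Gamma$ and have no common zero, so the Stone--Weierstrass theorem applies. Therefore~\eqref{eq:nu} yields
\[
\int|\Psi_\fp\rangle\langle\Psi_\fp|\,\nu_*(d\fp)=|\Psi_*\rangle\langle\Psi_*| .
\]
Thus $\nu_*$ has mass $\|\Psi_*\|^2$, almost every $\Psi_\fp$ is proportional to $\Psi_*$, and $\Psi_*$ takes its values in $\C\varphi$.

Finally, let $f$ have compact spectrum. For small $\eps$, $\cJ_\eps$ maps $e^{i\xi_*\cdot x/\eps}\varphi(x/\eps)f$ to $e^{i\xi_*\cdot x/\eps}f\otimes\varphi$. Moreover, $e^{ith^\eps_{\xi_*,E_*}(D)}(f\otimes\varphi)$ converges strongly to $(e^{ith_{n,\xi_*}(D)}f)\otimes\varphi$. Testing $\Psi^\eps_*(t)$ against $f\otimes\varphi$, we obtain
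\[
\Psi_*(t)=e^{-|t|}\big(e^{-ith_{n,\xi_*}(D)}\psi^{(n)}_{\xi_*}(0)\big)\otimes\varphi .
\]
The contribution of $\nu_*$ to~\eqref{eq:main} is therefore the one announced.\qed

\section{Proof of Theorem~\ref{th:generic}}\label{sec:generic}

\subsection{Two lemmas}
The first one is a form of the transversality theorem.

\begin{lemma}\label{lem:sard}
Let $Z\subset\cV\times\R^k$, with $k\ge0$. Assume that each $z\in Z$ has a neighborhood $O$ in $C^0(\T^d,\R)\times\R^k$ on which there is a smooth map $F(V,s)$, vanishing on $Z\cap O$, with one of the following properties:
\begin{enumerate}
\item $F$ takes values in some $\R^l$, $d_VF(z)$ is onto, and $d_sF$ is not onto at any point of $Z\cap O$;
\item $F$ takes values in a Banach space, and $d_VF(z)$ has infinite rank on $\cV$.
\end{enumerate}
Then the projection of $Z$ on $\cV$ is meagre.
\end{lemma}

\begin{proof}
Case (2) reduces to case (1) by composing $F$ with $k+1$ linear forms. In case (1), choose a finite-dimensional subspace $\cV_0\subset\cV$, and a neighborhood $O_1\times O_2\subset O$ of $z$ with $O_1$ open and $O_2$ compact, throughout which $d_VF|_{\cV_0}$ is onto.

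Consider the set of $V\in O_1\cap\cV$ for which there is $s\in O_2$ with $F(V,s)=0$ and $d_sF(V,s)$ not onto. It is relatively closed. By Sard's theorem, it meets each translate of $\cV_0$ in a null set. Hence it is nowhere dense. Countably many such neighborhoods cover $Z$.
\end{proof}

Let $H=-\frac12\Delta+V-E$ on $\R^d$, with $V\in\cV$ and $E\in\R$. By strong unique continuation~\cite{Aro}, a non-zero solution of $H\psi=0$ vanishes to finite order at every point. For a small ball $B$, let $\cG_0(x,y)$ be the Dirichlet Green function of $H$ in $B$. It is real and symmetric.

\begin{lemma}\label{lem:rank}
Let $K(x,y)$ be real and smooth on $\R^{2d}$, with $H_xK=0$ and $K(\cdot,y_0)\not\equiv0$. Let $B$ be a small ball centred at $y_0$. For every $K'\in C^\infty(B\times B)$, the operator with kernel $K\cG_0+K'$ has infinite rank on $C_c^\infty(B)$.
\end{lemma}

\begin{proof}
The range consists of smooth functions. If it is finite-dimensional, it is closed in $\mathcal D'(B)$. Applying the operator to approximations of $\delta_{y_0}$, we then find that $f(w)=(K\cG_0)(y_0+w,y_0)$ is smooth near $w=0$.

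The first non-zero homogeneous part $p(w)$ of the Taylor series of $K(y_0+w,y_0)$ is a harmonic polynomial. We distinguish three cases.
\begin{itemize}
\item If $d=1$, the derivative of $\cG_0$ jumps at $y_0$. Its product with a function vanishing to finite order is not smooth.
\item If $d=2$, then $f$ is asymptotic to a non-zero multiple of $p(w)\log|w|$ along any ray where $p\neq0$. This is impossible for a smooth function.
\item If $d\ge3$, then $f$ is asymptotic along such rays to a non-zero multiple of $p(w)|w|^{2-d}$, which must therefore be a polynomial. The irreducible polynomial $|w|^2$ then divides $p^2$, hence $p$. This is impossible for a non-zero harmonic polynomial.\qedhere
\end{itemize}
\end{proof}

Let $E$ be an eigenvalue of $P(\xi)$, and let $\mathcal R$ be the reduced resolvent of $P(\xi)$ at $E$. Set $\cG(x,y)=e^{i\xi\cdot x}\mathcal R(x,y)e^{-i\xi\cdot y}$. On $B\times B$, both $H_x\cG$ and $H_y\cG$ equal $\delta(x-y)$ plus a smooth function. Since $H_x+H_y$ is elliptic,
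\begin{equation}\label{eq:green}
\cG-\cG_0\in C^\infty(B\times B).
\end{equation}
Suppose that $E=\varrho(\xi)$ is simple, and write $\partial_\eta=\eta\cdot\nabla_\xi$. Differentiating the same two equations in $\xi$, we also get
\begin{equation}\label{eq:green2}
\partial_\eta\varrho=\dots=\partial_\eta^j\varrho=0\quad\Longrightarrow\quad\partial_\eta\cG,\dots,\partial^j_\eta\cG\in C^\infty(B\times B).
\end{equation}

\subsection{The crossings}
For each $m$, the triples $(V,\xi,E)$ of multiplicity $m$ are covered by countably many of the neighborhoods of Section~\ref{sec:reduced}. We work in one of them. There $A(V,\xi)$ is an $m\times m$ matrix, and multiplicity $m$ means that $A$ is scalar. Let $u_1,\dots,u_m$ be the orthonormal frame given by $J$, and let $\psi_j=e^{i\xi\cdot x}u_j$. In each step below, we discard a meagre set of potentials.

\smallskip

\emph{Step 1: the eigenvalues at $\xi\in\pi\Z^d$ are simple.} This is classical~\cite{Alb}. If $m\ge2$, then $u_1\overline{u_2}\not\equiv0$ by unique continuation. By~\eqref{eq:dA}, at a point where $A$ is scalar, the real or the imaginary part of $A_{12}$ has a non-zero differential in $V$. Apply Lemma~\ref{lem:sard}(1) with $k=0$.

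\smallskip

\emph{Step 2: if $\xi\notin\pi\Z^d$ and $A$ is scalar, the products $u_i\overline{u_j}$ are linearly independent.} Let $Z$ be the set of $(V,\xi,C)$ such that $\xi\notin\pi\Z^d$, $A$ is scalar, $C\ne0$ is a Hermitian matrix, and
\[
F(V,\xi,C):=\sum_{i,j}C_{ij}u_i\overline{u_j}\in L^1(\T^d)
\]
vanishes. At a point of $Z$, we have $d_Vu_i\cdot W=-\mathcal R(Wu_i)$ modulo the eigenspace. Up to an operator of finite rank, $d_VF$ thus has the kernel $-2\re(k\,\cG)$ on $B\times B$, where
\[
k(x,y)=\sum_{i,j}C_{ij}\overline{\psi_j}(x)\psi_i(y)\not\equiv0 .
\]
By~\eqref{eq:green}, this kernel is $-2K\cG_0$ plus a smooth function, with $K=\re k$.

Under the translation of $y$ by $n\in\Z^d$, the functions $k$ and $\overline k$ are multiplied by $e^{i\xi\cdot n}$ and $e^{-i\xi\cdot n}$. These characters are distinct, so $K\not\equiv0$. By Lemma~\ref{lem:rank}, $d_VF$ has infinite rank, and Lemma~\ref{lem:sard}(2) applies.

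\smallskip

\emph{Step 3: the crossings are transversal.} Let $F(V,\xi)$ be the traceless part of $A$. Consider a crossing of a potential which has not been discarded. By Steps 1 and 2 and by~\eqref{eq:dA}, $d_VF$ is onto the traceless Hermitian matrices. The crossing is transversal exactly when $d_\xi F$ is onto. Apply Lemma~\ref{lem:sard}(1) to the set of those crossings which are not transversal.

\subsection{The critical points}
Now $m=1$, and we write $\varrho$, $u$, $\psi$. Put $j=1$ if $\xi\notin\pi\Z^d$, and $j=2$ if $\xi\in\pi\Z^d$. In the second case $\xi$ is kept fixed, and $\nabla\varrho(\xi)=0$ because $\varrho$ is even and periodic.

\smallskip

\emph{Step 4: if $\eta\ne0$ and $\partial^j_\eta\varrho=0$, then $\partial^j_\eta|u|^2\not\equiv0$.} Let $Z$ be the set of $(V,\xi,\eta)$, with $\eta\neq0$, at which both $\partial_\eta^j\varrho$ and $F=\partial^j_\eta|u|^2$ vanish. The kernel of $d_VF$ is $-2\re\partial^j_\eta(k\,\cG)$, where $k(x,y)=\overline\psi(x)\psi(y)$. By~\eqref{eq:green} and~\eqref{eq:green2}, at a point of $Z$ it equals $-2K\cG_0$ plus a smooth function, where $K=\re\partial_\eta^jk$ satisfies $H_xK=0$.

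Differentiating the relation $k(x,y+n)=e^{i\xi\cdot n}k(x,y)$ gives
\[
K(x,y+n)=\re\Big(e^{i\xi\cdot n}\big((i\eta\cdot n)^jk(x,y)+q_{x,y}(n)\big)\Big),\qquad n\in\Z^d,
\]
where $q_{x,y}$ is a polynomial of degree less than $j$. If $j=1$, the characters $e^{\pm i\xi\cdot n}$ are distinct. If $j=2$, then $e^{i\xi\cdot n}=\pm1$ and $k$ is real, because the eigenvalue is simple. In both cases, $K\equiv0$ would force $k\equiv0$. So Lemmas~\ref{lem:rank} and~\ref{lem:sard}(2) apply.

\smallskip

\emph{Step 5: the critical points are non-degenerate.} We use the formula $d_V\varrho\cdot W=\int W|u|^2$, and consider only potentials which have not been discarded.

At a critical point $\xi\notin\pi\Z^d$, Step 4 says that the $d$ functions $\partial_{\xi_l}|u|^2$ are linearly independent. Hence $F=\nabla_\xi\varrho$ has a surjective differential in $V$. At a degenerate critical point, $d_\xi F$ is not onto, so Lemma~\ref{lem:sard}(1) applies.

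For $\xi\in\pi\Z^d$, take $F(V,\eta)=\Hess\varrho(\xi)\eta\cdot\eta$, and let $Z$ be the set where $\eta\ne0$ and $\Hess\varrho(\xi)\eta=0$. On $Z$ we have $F=0$ and $d_\eta F=0$, while $d_VF\ne0$ by Step 4. A last application of Lemma~\ref{lem:sard}(1) completes the proof.\qed

\appendix
\section{Examples: proof of Proposition~\ref{prop:opt}}\label{app:ex}

\subsection{Every profile occurs}
We prove (1). Let $\fp=(\omega,v,u_0)$, where $\omega=(0,\xi,E,h)$ is the limit of $\omega_k=(\eps_k,\xi_k,E_k,h_k)$ with $\eps_k>0$. Choose $\cB$ with $\xi$ in its interior. For a unit vector $f_1\in L^2(T)$, set $f(v'+z)=f_1(v')u_0(z)$, and define the data by
\[
U_0^{\eps_k}=e^{i\xi_k\cdot x/\eps_k}\,{\bf 1}_{|D|\le\eps_k^{-1/2}}f .
\]
We have $\pi_{\omega_k}(a)\to\pi_\omega(a)$ strongly. Since $\Pi_h(D)f=f$, we also have $e^{-ith_k(D)}f\to e^{-ith(D)}f$. After the change of variables $x=v'+tc+z$, the left-hand side of~\eqref{eq:nu} therefore equals
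\[
\int_T|f_1(v')|^2\,\langle\pi_{\omega,v'}(a)\Psi_\fp,\Psi_\fp\rangle\,dv' .
\]
Let $|f_1|^2$ tend to $\delta_v$ and take a diagonal sequence. Then~\eqref{eq:nu} holds with $\nu=\delta_\fp$. The data satisfy {\bf O}, because $f$ takes its values in the finite-dimensional space $\cE$.

\subsection{Threefold crossings}
We prove (3). Crossings of the type used here are studied in~\cite{AFL}. Let $c_j=\cos2\pi y_j$, $s_j=\sin2\pi y_j$, and
\[
\Vp=2\delta\big(\lambda\cos4\pi y_1+\lambda\cos4\pi y_2+c_1c_2\big).
\]
This potential has the symmetries of the square. At $\xi=0$, the free eigenvalue $2\pi^2$ has the eigenfunctions $c_1+c_2$, $c_1-c_2$, $s_1$, $s_2$, which lie in four different symmetry classes. The first order shifts of the eigenvalues are $\delta(\lambda+1)$, $\delta(\lambda-1)$, $-\delta\lambda$, $-\delta\lambda$. The last two eigenvalues are exactly equal, by symmetry.

For small $\delta$, the intermediate value theorem gives $\lambda$ near $-1/2$ for which the first eigenvalue equals the last two. By parity, on the resulting eigenspace $\cE\simeq\C\oplus\C^2$,
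\[
X(\eta)(u^0,u)=(\overline\alpha\,\eta\cdot u,\ \alpha u^0\eta),
\]
and $\alpha\ne0$ by continuity in $\delta$. Take $\xi_k=0$ and $E_k=E$ in~\eqref{eq:Q}. Then $Q_k=\eps_k^{-1}X(\eta)+\frac12d^2A(0)(\eta,\eta)$. In the limit, $\Pi_h(\eta)$ is the projector on $\ker X(\eta)=\{u^0=0,\ \eta\cdot u=0\}$. This family of subspaces has no translation invariance, so $N=\R^2$.

\smallskip

We prove (4). Let $p_2,\dots,p_d$ be distinct primes, and consider the sphere
\[
x_1^2+\sum_{j\ge2}x_j\Big(x_j-p_j+\frac1{p_j}\Big)=1 .
\]
An integer point on it has $x_j=p_jn_j$ with $n_j\in\Z$, and $x_1^2+\sum_j(p_j^2n_j(n_j-1)+n_j)=1$. So the integer points are exactly $\pm e_1,p_2e_2,\dots,p_de_d$, where $(e_j)$ is the canonical basis.

Hence, for $\Vp=0$ and a suitable $\xi_0$, the operator $P(\xi_0)$ has an eigenvalue $E_0$ of multiplicity $d+1$. Its plane waves have affinely independent momenta $k_0,\dots,k_d\in\xi_0+2\pi\Z^d$. For a Hermitian matrix $w$ with zero diagonal, set
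\begin{equation}\label{eq:Ww}
W_w(y)=\sum_{i\ne j}w_{ij}e^{i(k_i-k_j)\cdot y}.
\end{equation}
The differences $k_i-k_j$, $i\neq j$, are distinct. By~\eqref{eq:dA}, the differential at the origin of the map $(w,\theta,E)\mapsto A(W_w,\xi_0+\theta)-E_0-E$ is $w+\diag(\theta\cdot k_j)-E$. This is an isomorphism onto the Hermitian matrices.

Since $d+1\ge9$, there are vectors $r_0,\dots,r_d\in\C^3$ such that the $|r_j\rangle\langle r_j|$ span the $3\times3$ Hermitian matrices. The compressions of the real diagonal matrices to $\cE'=\{(\langle z,r_j\rangle)_j:z\in\C^3\}$ then span the Hermitian operators of $\cE'$.

Let $M$ be the orthogonal projector on $\cE'^\perp$. For small $\delta>0$, the inverse function theorem gives a solution of $A-E_0-E=\delta M$. It is a triple crossing, which is transversal if $\delta$ is small enough. By the implicit function theorem, it persists for all nearby potentials.

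\subsection{Flat critical points at high energy}
The next lemma combines a circle of Schinzel's type~\cite{Sch} with the three-wave model of a monkey saddle, which is familiar in the physics of van Hove singularities.

\begin{lemma}\label{lem:flat}
Let $d=2$. There is $r>0$ with the following property. For every $\beta\in\R$, the potentials having a point of some $\Lambda_n$ at which $\Hess\varrho_n=\beta\Id$ are dense in $\{V\in\cV:\|V\|_\infty<r\}$.
\end{lemma}

\begin{proof}
Below, $r$ is a small absolute constant, and the constants in $O(\cdot)$ are absolute. It suffices to approximate a trigonometric polynomial $V_0$ with $\|V_0\|_\infty<r$. We identify $\R^2$ with $\C$.

\smallskip

\emph{Three isolated plane waves.} By Hecke's theorem on Gaussian primes in sectors and residue classes~\cite{Hec}, there are arbitrarily large Gaussian primes $\varpi\equiv1\bmod3$ with $|\arg\varpi-\pi/3|<r$. Let $\xi_0=2\pi/3$ and $L=\frac{2\pi}3|\varpi|^2$. By unique factorization, the points of $\xi_0+2\pi\Z^2$ of modulus $L$ are exactly
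\[
(k_1,k_2,k_3)=\tfrac{2\pi}3\big(|\varpi|^2,\varpi^2,\overline\varpi^2\big).
\]
We have $k_j/L=\omega_j+O(r)$, where $\omega_j$ are the cube roots of unity. For the free operator $P_0$ at $\xi_0$, the eigenvalue $E_0=L^2/2$ is triple. Its distance to the rest of the spectrum is at least $2\pi^2/9>2$.

Let $A(V,\theta)$ be the reduced matrix at $\xi_0+\theta/L$, minus $E_0$. On the circle $|z-E_0|=1$, the operators $(P_0-z)^{-1}$ and $L^{-1}(\xi_0+D_y)(P_0-z)^{-1}$ are $O(1)$. By the Neumann series, $A$ is holomorphic and $O(1)$ on a complex ball of $C^0(\T^2)\times\C^2$ whose radius does not depend on $L$.

The term of degree $j$ in $V$ of $A(V_0,\theta)$ is $O(2^{-j})$. It is a sum of products of Fourier multipliers and of $j$ multiplications by $V_0$. Since $|k_i-k_l|\ge L$ for $i\neq l$, it is diagonal as long as $j$ is less than a multiple of $L$. Hence the off-diagonal entries of $A(V_0,\theta)$ are $O(e^{-\alpha L})$, for some $\alpha>0$ depending on $V_0$.

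\smallskip

\emph{Prescribing the reduced matrix.} Put $\mathsf D(\theta)=\diag(\theta\cdot\omega_j)$, define $W_w$ by~\eqref{eq:Ww}, and let $\delta=e^{-\sqrt L}$ with $L$ large. Consider the map
\[
(w,\theta,E)\mapsto A(V_0+W_w,\theta)-E .
\]
It is $O(r)$ at the origin. On a ball of radius $O(r)$, its differential is within $O(r)$ of the isomorphism $w+\mathsf D(\theta)-E$. By the contraction principle, for every Hermitian $M$ with $\|M\|\le2$, the equation
\[
A(V_0+W_w,\theta)-E=\delta M
\]
has a solution of size $O(r)$ which depends continuously on $M$. Its off-diagonal entries give $|w|=O(\delta+e^{-\alpha L})+O(r)|w|$. So $w=O(\delta)$, and $W_w\to0$ in $C^\infty$ as $L\to\infty$.

\smallskip

\emph{Choice of $M$.} Let $e\in\R^3$ be a unit vector close to $e_*=(1,1,1)/\sqrt3$. Let $S$ be a real symmetric matrix with $Se=0$ and $\|S\|\le1/2$. Define $M$ by $Me=0$ and $M=(S+i\,e\times)^{-1}$ on $e^\perp$. Then $E$ is a simple eigenvalue of $A$, which continues to a function $\mu(\theta)$.

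We have $\partial_\eta A=\mathsf D(\eta)+O(r)$ for $|\eta|=1$, and $\langle e\times x,x\rangle=0$ for real $x$. The first and second order perturbation formulas therefore give
\[
\partial_\eta\mu=\langle\mathsf D(\eta)e,e\rangle+O(r),\qquad\delta\,\partial^2_\eta\mu=-2\langle S\,\mathsf D(\eta)e,\mathsf D(\eta)e\rangle+O(r).
\]
The main terms define a map from the five parameters $(e,S)$ to pairs formed by a linear and a quadratic form on $\R^2$. This map vanishes at $(e_*,0)$. It is a local diffeomorphism there, because $\eta\mapsto\mathsf D(\eta)e_*$ is an isomorphism onto $e_*^\perp$.

If $r$ is small enough and $L$ is large, Brouwer's theorem provides $(e,S)$ with $\nabla\mu=0$ and $\delta\Hess\mu=\delta L^{-2}\beta\Id$. In the variable $\xi=\xi_0+\theta/L$, the Hessian is $\beta\Id$.
\end{proof}

We prove (2). Take $\beta=0$ in Lemma~\ref{lem:flat}, and let $\xi$ be the critical point. The function $\varrho_n$ is not constant near $\xi$, since a periodic Schr\"odinger operator has no eigenvalue~\cite{Tho}. Choose $\xi_k\to\xi$ with $\eps_k:=|\nabla\varrho_n(\xi_k)|>0$, and put $E_k=\varrho_n(\xi_k)$. By Lemma~\ref{lem:disp}(1), a subsequence gives $h(\eta)=c\cdot\eta$ with $|c|=1$.

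\smallskip

We prove (5), first for $d=2$. The potentials having a non-degenerate critical point with $\|\Hess\varrho_n\|<1/j$ form an open set. By Lemma~\ref{lem:flat}, it is dense in $\{\|V\|_\infty<r\}$. So a generic potential in this ball satisfies the conclusion of Theorem~\ref{th:generic} and has critical points $\xi_j\in\Lambda_{n_j}$ whose Hessians $B_j$ tend to $0$.

Take $\Ve=0$ and $f\neq0$ with compact spectrum. By Theorem~\ref{th:scalar}, the data $e^{i\xi_j\cdot x/\eps}\varphi_{n_j}(x/\eps,\xi_j)f(x)$ give the limit density $|e^{-itB_jD\cdot D/2}f|^2$. There is no other term in the sum, because this one carries all the mass. A diagonal sequence in $(\eps,j)$ is bounded in $L^2$, and has the time-independent limit density $|f(x)|^2$.

On the other hand, every profile of this potential evolves by a free Schr\"odinger equation with non-degenerate Hessian. By dominated convergence, the right-hand side of~\eqref{eq:main} with $t_2=t_1+1$ tends to $0$ as $t_1\to\infty$, for every finite measure $\nu$. Thus no $\nu$ represents the limit.

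For $d\ge3$, write $x=(x',x'')\in\R^2\times\R^{d-2}$. Use the same potential as a function of $y'$ alone, and multiply the data by a fixed non-zero function of $x''$. The limit density then has constant mass in each slab $\{|x'|\le R\}$.

The operator $P(\xi)$ is now the direct sum of the scalar branches $\varrho_n(\xi')+\frac12|\xi''+k''|^2$. So every tangent Hamiltonian is a direct sum of scalar polynomials with quadratic parts $\frac12\Hess\varrho_n(\xi')\eta'\cdot\eta'+\frac12|\eta''|^2$, where $\xi'\in\Lambda_n$. For each profile, the mass in a slab tends to $0$ as $t\to\infty$. Formula~\eqref{eq:main} would extend to slabs by monotone convergence, and we obtain the same contradiction.\qed

\end{document}
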